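\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Hit}{\operatorname{Hit}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Len}{\operatorname{Len}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cC}{\mathcal C}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\par\smallskip}

\title{Compactness of the pressure completion\\ of the Hitchin moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the moduli space of Hitchin representations of a closed surface group into $\mathrm{PSL}_d(\R)$, $d\ge3$, has compact metric completion for the pressure metric of a symmetric Finsler length. We also show that the mapping class group fixes a point in the completion of the Hitchin component, in every genus including two.
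\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$. The Weil--Petersson metric on its Teichm\"uller space is incomplete. By a theorem of Masur \cite{Ma76}, the completion of the moduli space is the Deligne--Mumford compactification, so it is compact.

For $d\ge3$, the \emph{Hitchin component} $\Hit(S)$ consists of the conjugacy classes of representations $\pi_1(S)\to\mathrm{PSL}_d(\R)$ that deform to a Fuchsian one \cite{Hi92,La06,FG06}. Bridgeman, Canary, Labourie and Sambarino \cite{BCLS15} extended the Weil--Petersson metric to $\Hit(S)$, starting from a length function. Let $\lambda$ be the Jordan projection and $\omega_k(x)=x_1+\dots+x_k$. We use the lengths
\begin{equation}\label{eq:phi}
\ell(\eta)=\sum_{k=1}^{d-1}a_k\,\omega_k\bigl(\lambda(\rho(\eta))\bigr),\qquad a_k=a_{d-k}\ge0,\quad a_1>0 .
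\end{equation}
They include the Hilbert length and the translation lengths of all the Finsler metrics considered by Blayac, Hamenst\"adt and Marty \cite{BHM25}. The resulting path metric is the \emph{pressure metric}. It is invariant under the mapping class group $\Mod(S)$.

The problem of understanding its completion is raised in \cite{BCS18}. Pinching curves is now only one of many ways to degenerate. For instance, the entropy can tend to zero while no curve becomes short \cite{Zh15}, and the limits are then actions on buildings \cite{Pa12}. Our main result says that the compactness in Masur's theorem survives.

\begin{maintheorem}\label{A}
For all $g\ge2$, $d\ge3$ and all lengths as in \eqref{eq:phi}, the moduli space $\Hit(S)/\Mod(S)$ is totally bounded for the pressure metric. Hence its metric completion is compact.
\end{maintheorem}

The closest earlier work is that of Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM25}. Using the geometric control from \cite{BHM25}, they show that grafting rays issuing from Fuchsian representations have finite length. Theorem~\ref{A} concerns all degenerations, and most of these have no Fuchsian model.

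For $g\ge3$, they also show that the mapping class groups of certain proper subsurfaces have fixed points in the completion of $\Hit(S)$. Their argument hides a deformation behind a disjoint subsurface of larger entropy, as Aougab, Clay and Rieck \cite{ACR23} did for outer space. In genus two there is not enough room to hide generators of $\Mod(S)$ in this way. We use the winding of geodesics about a pinched curve instead.

\begin{maintheorem}\label{B}
For all $g\ge2$, $d\ge3$ and all lengths as in \eqref{eq:phi}, the group $\Mod(S)$ fixes a point of the metric completion of $\Hit(S)$.
\end{maintheorem}

The distance to this point is a Lipschitz function on a totally bounded space. This answers a question of \cite{BHMM25} in every genus.

\begin{maincorollary}
The Hitchin component has finite diameter for the pressure metric.
\end{maincorollary}

We do not determine which degenerations have the same limit. Our proofs use the symmetry $a_k=a_{d-k}$, so they do not cover the metric defined by $\omega_1$ alone.

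\medskip\noindent
{\bf Organization of the article and outline of the proofs.}
By positivity, a length is the free energy of a one-dimensional system with positive weights. The pressure norm is controlled by the second derivative of this free energy, which is a variance. Section~\ref{s1} recalls the necessary background.

In Section~\ref{s2} we show that the system loses its memory whenever a geodesic winds several times about a closed curve, with constants independent of the representation. This cuts geodesics into nearly independent \emph{blocks}. A related coding by windings appears in \cite{Zh15}.

Section~\ref{s3} shows that grafting to infinity along a rarely crossed curve has small length. Section~\ref{s4} treats a second deformation, the rescaling of well-chosen Fock--Goncharov coordinates. It amounts to raising the temperature of the system, and it has small length until a part of the surface reaches bounded size. Alternating these two deformations proves Theorem~\ref{A} in Section~\ref{s5}. Theorem~\ref{B} is proved in Section~\ref{s6}.

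\section{Hitchin representations and the pressure metric}\label{s1}

This section fixes notation and recalls known facts. The letter $C$ denotes large constants. These, and the constants in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $d$, $g$, the $a_k$, and any bounds assumed in the statement at hand.

\head{Pieces}
Curves are geodesics of an auxiliary hyperbolic metric, which we change when convenient. A \emph{piece} $Y$ is either $S$ or the completion of a component of the complement of a simple multicurve. Its fundamental group $\Gamma_Y$ preserves a convex set $\tilde Y\subset\mathbb H^2$. We write $\Hit(Y)$ for the space of restrictions of Hitchin representations to $\Gamma_Y$. Representations of the pieces of a multicurve can be glued whenever their eigenvalues match \cite{BD14}.

Let $\sys$ be the least length of a non-peripheral closed curve in $Y$, and let $h$ be the \emph{entropy}, the exponential growth rate of closed curves in $Y$. We normalize $\sum a_kk(d-k)=2$. Then Fuchsian lengths are hyperbolic lengths, and $h\le1$ by \cite{PS17}. The \emph{gaps} of a curve are the numbers $\alpha_k=\lambda_k-\lambda_{k+1}>0$.

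\head{Currents}
Let $\xi$ be the Frenet limit curve \cite{La06}, and put $\langle x,y\rangle_k=|\xi^{d-k}(x)\wedge\xi^k(y)|$ for some choice of volume elements. For $x,x',y,y'$ in cyclic order, the formula
\begin{equation}\label{eq:box}
\mu_k([x,x']\times[y,y'])=\log\frac{\langle x,y\rangle_k\langle x',y'\rangle_k}{\langle x',y\rangle_k\langle x,y'\rangle_k}
\end{equation}
defines an invariant measure on oriented geodesics, without atoms and of full support \cite{MZ19}. Reversal of orientation exchanges $\mu_k$ and $\mu_{d-k}$. Put $\mu=\frac14\sum a_k\mu_k$. The geodesics crossing one period of the axis of $\eta$ have $\mu$-mass $\ell(\eta)$.

Let $D(p,q)$ be the $\mu$-mass of the geodesics separating $p$ from $q$. This is a continuous invariant metric on $\mathbb H^2$ whose geodesics are exactly the hyperbolic ones, see \cite{DM22}. Lengths and distances refer to $D$ unless we say otherwise.

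If $c,g\in\Gamma_Y$ do not commute, the words $c^{n_1}g\cdots c^{n_j}g$ are distinct. The Poincar\'e series converges beyond $h$, so for every point $p$
\begin{equation}\label{eq:free}
\sum_{n\in\mathbb Z}e^{-hD(p,c^np)}\le e^{hD(p,gp)} .
\end{equation}
In particular, $c$ and $g$ cannot both move $p$ by less than $1/(2h)$.

\head{The pressure norm}
Let $m$ be the measure of maximal entropy of $Y$, viewed as a current of length one. If a quantity $Q$ is additive along geodesics, $m(Q)$ is its mean per unit length. The \emph{frequency} of an event is the mean number of its occurrences. The measure $m$ is ergodic, and
\[m=m_0\,e^{2h(a|b)_p}\,\nu_p(da)\,\nu_p(db),\]
where $m_0$ is a constant, $(\nu_p)$ is the Patterson--Sullivan density and $(a|b)_p$ is the Gromov product for $D$ \cite{Sa14}.

The squared pressure norm of a path $\rho_t$ in $\Hit(Y)$ is the second derivative at $s=t$ of $(h_s/h_t)\,m_t(\ell_s)$. The first derivative vanishes \cite{BCLS15}. Hence $\theta:=m(\ell')=-h'/h$, and
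\begin{equation}\label{eq:norm}
\|\rho'\|_Y^2=-\theta'-\theta^2+m(\ell'').
\end{equation}
By Cauchy--Schwarz, the length of the path over an interval $J$ satisfies
\begin{equation}\label{eq:len}
\Len_Y(J)^2\le|J|\Bigl(2\sup_J|\theta|+\int_Jm_t(\ell_t'')\,dt\Bigr).
\end{equation}

\head{Coordinates}
A \emph{triangulation} of $Y$ is a geodesic lamination with finitely many leaves whose complementary regions are ideal triangles. Unless we say otherwise, its closed leaves are the boundary curves, or one non-separating curve if $Y=S$. We use the following facts from \cite[\S9]{FG06} and \cite{BD14,BD17}.

The flags at the ends of a lifted leaf determine a basis of $\R^d$, up to scaling. If a geodesic crosses $e$ and then $e'$, the \emph{transition matrix} $M(e,e')$ between suitably normalized bases is totally nonnegative. It is totally positive if $e$ and $e'$ have no common endpoint. Its corner minors are pairings $\langle x,y\rangle_k$ of an endpoint of $e$ with an endpoint of $e'$. The holonomy $\rho(\eta)$ is conjugate to $M(e,\eta e)$.

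The logarithms of the triple ratios and double ratios, with a gluing parameter for each interior closed leaf, are coordinates on $\Hit(Y)$. The gaps of the closed leaves are linear forms, and $\Hit(Y)$ is the cone on which they are positive. Crossing a triangle multiplies $M$ by a triangular matrix of determinant one, whose minors are sums of boundedly many exponentials of linear forms. Approaching a closed leaf gives a convergent infinite product. Its minors are finite sums of such exponentials, multiplied by geometric series whose ratios are products of the $e^{-\alpha_k}$.

It follows that each $\ell(\eta)$ is convex in the coordinates \cite{Ki61,Gu26}. Replacing sums by maxima defines the \emph{tropical length} $T_x(\eta)$, which is homogeneous in $x$. It differs from $\ell_x(\eta)$ by $O(1)$ for each triangle crossed. Crossing a closed leaf whose gaps are $\gtrsim1$ contributes only $O(1)$ to this error.

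\begin{lemma}\label{proper}
Fix a hyperbolic metric and a triangulation on $Y$. Suppose that $\ell$ is at most $B\ge1$ times the hyperbolic length on all closed curves. If $Y=S$, the representation lies in a compact set depending on $B$. Otherwise its coordinates are $O(B)$.
\end{lemma}

\begin{proof}
The first claim holds because all traces are bounded and $\Hit(S)$ is closed in the character variety. For the second, fix $x_0\in\Hit(Y)$. By convexity, $x_0+(x-x_0)/B$ satisfies the hypothesis with a fixed constant. The set of such points is convex. If it were unbounded, it would contain a ray from $x_0$, along which the boundary gaps would be constant. The Hitchin double \cite{LM09} is built with involutions that are polynomials in the boundary holonomies. So the doubles of this ray would have bounded traces, contradicting the first claim.
\end{proof}

\section{Windings and blocks}\label{s2}

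The goal of this section is to decompose lengths, their second derivatives and the measure $m$ into nearly independent contributions.

\subsection{The cost of winding}

Let $c$ be a closed curve. Let $\sigma_k(n)$ be the Schur function of the partition with $k$ parts equal to $n$, evaluated at the eigenvalues of $\rho(c)$. Put
\[\Psi_c(n)=\sum_ka_k\log\sigma_k(n),\qquad R_c=\sum_{n\ge0}e^{-h\Psi_c(n)} .\]
We have $\sigma_k(n)=e^{n\omega_k}F_k(n)$. Here $F_k(n)$ is a sum over plane partitions in a $k\times(d-k)\times n$ box, in which each part $j$ has weight $e^{-j\alpha}$ for one of the gaps $\alpha$. There are $\asymp n^{k(d-k)}$ terms, and $\sigma_k(n)$ is at least their number, by the inequality of arithmetic and geometric means. So $\Psi_c(n)-n\ell(c)$ is nondecreasing, and for $n\ge1$
\begin{equation}\label{eq:Psi}
\max\bigl(n\ell(c),\,2\log n-C\bigr)\le\Psi_c(n)\le n\ell(c)+2\log n+C .
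\end{equation}
Halving the parts and rounding down is a boundedly-to-one map. Therefore
\begin{equation}\label{eq:doubling}
F_k(n)\text{ changes by a bounded factor if each gap changes by a factor at most }2 .
\end{equation}

\begin{lemma}\label{schur}
Let $N_0=d+2$, and let $a$ be a boundary point not fixed by $c$.
\begin{enumerate}
\item The box $[a,ca]\times[c^{N_0}a,c^+]$ has $\mu_k$-mass $O(1)$.
\item If $b\in[c^ja,c^{j+1}a]$ with $N_0\le j\le C$, then $\langle a,c^nb\rangle_k\asymp\sigma_k(n)\langle a,b\rangle_k$ for all $n\ge0$, when volume elements are transported by $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $\xi^1$ equivariantly to $\R^d$ on the arc from $c^-$ to $c^+$ through $a$. Take increasing tuples $x$ of $d-k$ points and $y$ of $k$ points, with $x$ preceding $y$. Let $\Delta(x,y)>0$ be the absolute value of the determinant of their lifts, and put
\[r(x,y)=\Delta(x,cy)/\Delta(x,y)=\Delta(c^{-1}x,y)/\Delta(x,y).\]
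By the three-term Pl\"ucker relation, $r$ increases with each point of $x$ and decreases with each point of $y$.

Suppose that both tuples consist of consecutive points of the orbit of $a$, with $j$ points skipped between them. The bialternant formula gives $r=r_j:=\sigma_k(j+1)/\sigma_k(j)$. Pieri's rule gives $e^{\omega_k}\le r_j\lesssim e^{\omega_k}$. Now let general tuples collapse to $a$ and $b$. The Frenet property yields
\[r_{j+2}\le\langle a,cb\rangle_k/\langle a,b\rangle_k\le r_{j-d-1}\qquad\text{for }b\in[c^ja,c^{j+1}a],\ j>d .\]
Multiplying these inequalities proves (2). By \eqref{eq:box}, the mass in (1) equals $\log(\langle a,c^{N_0}a\rangle_k/\langle a,c^{N_0-1}a\rangle_k)-\omega_k$, which is bounded.
\end{proof}

\subsection{Markers and blocks}

Fix a triangulation of $Y$ and a set of closed leaves, the \emph{marker curves}. Let $L\ge1$ bound their lengths. We choose the auxiliary metric so that they have hyperbolic length one. On each side of a lift $\tilde c$ of a marker curve, let $H$ be the boundary of a collar. We take it so thin that a geodesic meeting $H$ but not $\tilde c$ turns at least $N_0$ times about $\tilde c$. The sides of marker curves in $Y$ are called \emph{types}. For each type $i$ fix a point $y_i$ on $H$.

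A \emph{run} of a geodesic is a maximal sequence of consecutively crossed leaves that spiral to the same lift of a closed leaf, from the same side. Fix $N_1\ge 10N_0$ so large that a finite run of $N_1$ turns about a marker curve forces the geodesic to cross $H$. A \emph{marker} is a finite run of $N_1+n$ turns about a marker curve, with $n\ge1$. We call $n$ its \emph{winding number}. Let $f_i$ be the frequency of markers of type $i$, and $f=\sum f_i$.

A \emph{block} $w$ records, up to $\Gamma_Y$, the last leaf of a marker, the first leaf of the next marker, and the directions of the two windings. It does not record their winding numbers. We attach three numbers to it.
\begin{itemize}
\item $m(w)$ is its frequency.
\item $N(w)$ is the number of leaves crossed between the two markers. A closed leaf together with its two infinite runs counts as one.
\item $|w|$ is the distance between the translates of the $y_i$ at which $w$ leaves the first collar and enters the second.
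\end{itemize}
Put $\bar N=\sum m(w)(N(w)+1)$. For a closed geodesic $\eta$, let $N(\eta)$ be the sum of $N(w)+1$ over its blocks, or the number of leaves crossed if it has no marker. Let $\bar\eta$ be obtained from $\eta$ by shortening every marker to $N_1$ turns.

We write $\approx$ for equality up to a factor $Ce^{ChL}$.

\begin{lemma}\label{gibbs}
\begin{enumerate}
\item $D(y_i,c^ny_i)=\Psi_c(n)+O(1)$ for $n\ge0$.
\item For a block $w$ from type $i$ on $c$ to type $j$ on $c'$, put $p(w)=\sqrt{R_cR_{c'}}\,e^{-h|w|}$. Then $m(w)\approx\sqrt{f_if_j}\,p(w)$, and $\sum_wp(w)\lesssim e^{ChL}$.
\item Given the past, the winding number of a marker on $c$ has law $\approx e^{-h\Psi_c(n)}/R_c$. Here $L$ may be replaced by $\ell(c)+1$.
\item $f\lesssim\min(h,1/\sys)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A geodesic meets $H$ at most twice. Those that cross $\tilde c$ have mass $\ell(c)$ per period. The others that meet $H$ have bounded mass per period, by Lemma~\ref{schur}(1). So a period of $H$ has length $O(\ell(c)+1)$.

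The geodesics that cross $\tilde c$ and separate $y_i$ from $c^ny_i$ have mass $n\ell(c)$. Up to bounded mass, the other separating geodesics form a box $[c^-,a]\times[b,c^nb]$ as in Lemma~\ref{schur}(2), its mirror image, and their reverses. By that lemma their mass is $\Psi_c(n)-n\ell(c)+O(1)$. This proves (1).

Let $V_i$ be the $\nu_{y_i}$-measure of the fundamental interval of $c$ facing $y_i$. By (1), its $n$-th translate has measure $\approx V_ie^{-h\Psi_c(n)}$. This gives (3). It also shows that the endpoints of geodesics that wind from $y_i$ in a given direction have measure $\approx V_iR_c$. The geodesics with block $w$ form the product of two such sets, and they pass within $O(L)$ of both ends of $w$. Hence
\[f_i\approx m_0V_i^2R_c,\qquad m(w)\approx m_0V_iV_jR_cR_{c'}e^{-h|w|}.\]
This gives (2), since the blocks from $i$ to $j$ have total frequency at most $\min(f_i,f_j)$.

A segment containing two markers contains two loops $g,g'$ that do not commute. Its length is $\gtrsim1/h$ by \eqref{eq:free}. It is also $\gtrsim\sys$, because $g$, $g'$, $gg'$ and $gg'^{-1}$ cannot all be peripheral. This proves (4).
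\end{proof}

We record one more consequence of the first paragraph of this proof. Let $\hat w$ be the closed geodesic that follows $w$ and returns, turning a fixed large number of times at both ends. Then
\begin{equation}\label{eq:hat}
\ell(\hat w)=2|w|+O(L).
\end{equation}

\begin{lemma}\label{entropy}
The mean winding number of a marker on $c$ is $O(1+1/(h\ell(c)))$. Let $W$ be the mean per unit length of $\sum\log n$, summed over markers. Then $W\le h+Cf$. If there is no interior closed leaf, then for $0<\beta\le\frac12$
\[h\le(1+\beta)W+C\bar N\log(1/\beta).\]
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{gibbs}(3), since $\Psi_c(n)-n\ell(c)$ is nondecreasing. If $h\ell(c)\ge1$, it bounds the mean of $\log n$. If $h\ell(c)\le1$, the conditional probability of $n$ is $O(1/n)$, so its conditional entropy is at least the mean of $\log n$ minus $C$. Abramov's formula gives $W\le h+Cf$. For the last claim, encode a winding number with the weights $\beta n^{-1-\beta}/C$ and a block with the weights $C^{-N(w)-1}$, and apply Gibbs' inequality.
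\end{proof}

\subsection{Second derivatives}

\begin{lemma}\label{chain}
Let $\eta$ be a closed geodesic with markers on curves $c_j$, of winding numbers $n_j$. Then
\begin{equation}\label{eq:trunc}
\ell(\eta)=\ell(\bar\eta)+\sum_j\bigl(\Psi_{c_j}(n_j)+O(1)\bigr).
\end{equation}
Along an affine path in the coordinates,
\[\ell''(\eta)\lesssim\sum_k\sum_j\Bigl((\log Z_j)''+\max_\kappa\bigl(|(\log\kappa)'|^2+|(\log\kappa)''|\bigr)\Bigr).\]
Here $Z_j$ is a corner $k\times k$ minor of the transition matrix along the $j$-th block, prolonged into the adjacent markers. Shortening such a marker divides $Z_j$ by $\sigma_k(n)$, up to a bounded factor, or leaves it unchanged. The functions $\kappa\asymp1$ are ratios of products of minors of transition matrices across boundedly many triangles.
\end{lemma}

\begin{proof}
For a totally positive matrix, Sylvester's identity shows that the logarithm of the $(I,J)$ minor has mixed differences of constant sign in $I$ and $J$. So all cross ratios of entries of $\Lambda^kM(e,e')$ are bounded in terms of the cross ratio of the corner entries. The logarithm of the latter is the $\mu_k$-mass of the box between $e$ and $e'$.

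In each marker, take the $N_0+1$ turns at the end where the free endpoints of the leaves are farthest from their common endpoint. Add the adjacent leaf outside the run. By Lemma~\ref{schur}(1), the matrix $Q=\Lambda^kM$ of this segment has bounded cross ratios. Two such segments may overlap, but three cannot, and we merge overlapping ones. With $(I_0,J_0)$ a corner,
\[Q(I,J)=\kappa(I,J)\,\frac{Q(I,J_0)\,Q(I_0,J)}{Q(I_0,J_0)},\qquad\kappa\asymp1 .\]
Write $\Lambda^k\rho(\eta)$ as a cyclic product $\prod A_jQ_j$, and put $Z_j=(Q_{j-1}A_jQ_j)(I_0,J_0)$. Then
\[\omega_k(\lambda(\rho(\eta)))=\sum_j\bigl(\log Z_j-\log Q_j(I_0,J_0)+O(1)\bigr).\]
The removable turns of each marker lie in exactly one $A_j$. Since $Z_j$ is a pairing, Lemma~\ref{schur}(2) gives the claim about shortening, and \eqref{eq:trunc} follows.

Expand each $Z_j$ as a positive sum of terms proportional to $e^{tX_j}$, indexed by $X_j$ and by the two matrix indices of $A_j$. Normalizing gives a probability law in which $X_j$ has variance $(\log Z_j)''$. The expansion of a high power of the whole product is the product of these laws, reweighted by factors $\kappa\asymp1$ between neighbours. This is a Markov chain whose transition densities with respect to the original laws are bounded above and below. Its correlations decay exponentially, so the variance of a sum is at most a constant times the sum of the original variances. The second derivative of the logarithm of the expansion is
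\[\operatorname{Var}\sum_j\bigl(X_j+(\log\kappa_j)'\bigr)+\mathbb E\sum_j(\log\kappa_j)''-\sum_j(\log Q_j(I_0,J_0))''.\]
The last term is nonpositive. Dividing by the power and passing to the limit proves the lemma.
\end{proof}

Inequalities of this kind pass to means with respect to $m$. Indeed, one closes up long segments of a generic geodesic at a marker and applies the ergodic theorem.

\section{Grafting to infinity}\label{s3}

In this section we estimate the length of grafting rays issuing from arbitrary Hitchin representations. We then define limit points attached to multicurves.

Let $\gamma$ be an oriented simple closed curve in the interior of $Y$. \emph{Bending} along $\gamma$ by a trace-free diagonal matrix $x$ inserts $e^x$, written in the eigenbasis of $\gamma$, at each crossing. The \emph{grafting ray} is the bending by $tz$, $t\ge0$, where $z$ is the trace-free part of $\operatorname{diag}(1,0,\dots,0,1)$. Reversing $\gamma$ replaces $z$ by $-z$.

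\subsection{The height of a curve}

For $a,b$ on opposite sides of a lift $\tilde\gamma$, let $G(a,b)$ be the mass of the geodesics that cross both $\tilde\gamma$ and $(a,b)$. Moving $a$ or $b$ by at most one period changes $G$ by at most $\ell(\gamma)$. Put
\[\Phi=\inf G,\qquad\chi=\inf_{\eta\subset Y}\ell(\eta)/i(\eta,\gamma).\]
We call $\Phi$ the \emph{height} of $\gamma$.

\begin{lemma}\label{height}
\begin{enumerate}
\item $\chi=\chi^\circ+\Phi+O(\ell(\gamma))$, where $\chi^\circ\ge0$ is invariant under bending along $\gamma$. Some closed curve crossing $\gamma$ has length $O(\chi+\ell(\gamma))$.
\item Under bending by $tz$, the height $\Phi_t$ is within $O(\ell(\gamma))$ of a convex function, and $\Phi_t+\Phi_{t'}\ge|t-t'|/C-C\ell(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A geodesic crossing the axis of $\eta$ either crosses some of the lifts of $\gamma$ met by this axis, or separates two consecutive ones. The mass $w_j$ of geodesics separating two consecutive lifts is invariant under bending. The geodesics crossing both lifts have mass at most $\ell(\gamma)$. Hence $\ell(\eta)=\sum_j(w_j+G_j+O(\ell(\gamma)))$, summed over the crossings. Changing the twisting at each crossing makes $G_j\le\Phi+2\ell(\gamma)$ without changing the $w_j$. This gives the formula for $\chi$. Choose two consecutive arcs with at most the average value of $w_j+w_{j+1}$. One of them, or both together, close up to the required curve.

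For (2), take $a,b$ in the limit sets of the two pieces adjacent to $\tilde\gamma$. Bending by $x$ replaces $\xi(b)$ by $e^x\xi(b)$. By \eqref{eq:box}, $G=\frac12\sum a_kG_k(x)$, where
\[G_k(x)=2\log\sum_{|I|=k}p_Ie^{x_I}-\log\bigl(p_{I_+}e^{x_{I_+}}\,p_{I_-}e^{x_{I_-}}\bigr)\ge0 .\]
Here $x_I=\sum_{i\in I}x_i$, the sets $I_\pm$ are the first and last $k$ indices, and $p_I>0$ are the terms of $\langle a,b\rangle_k$ in the eigenbasis. So $\Phi_t$ is within $O(\ell(\gamma))$ of $\inf_{n\in\R}G(tz+n\lambda(\gamma))$, which is convex.

Let $q_i$ be the product of $p_{\{i\}}$ and the coefficient of the complementary set. It is a product of two factors $|u_{i1}(u^{-1})_{di}|$, one for $a$ and one for $b$, where $u$ is totally positive and lower unitriangular. Fischer's inequality \cite{An87} gives $q_2\ge q_1$ and $q_{d-1}\ge q_d$. Keep one term in each sum and put $y=x-x'$. Then
\[G(x)+G(x')\gtrsim\max\bigl(|y_1-y_d|,|y_2-y_d|,|y_1-y_{d-1}|\bigr)\gtrsim|\alpha_1(y)|+|\alpha_{d-1}(y)| .\]
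Since $\alpha_1(z)=1=-\alpha_{d-1}(z)$, the right side is at least $|t-t'|$ when $y\in(t-t')z+\R\lambda(\gamma)$.
\end{proof}

We say that $\gamma$ is oriented \emph{outward} if the convex function is nondecreasing for $t\ge0$. One of the two orientations is outward. For it, and all $t\ge0$,
\begin{equation}\label{eq:out}
\Phi_t\ge\max(\Phi_0,t/C)-C\ell(\gamma),\qquad\chi_t\ge\chi_0-C\ell(\gamma).
\end{equation}

\subsection{The length of bending paths}

\begin{proposition}\label{bend}
Bend along $\gamma$ in a direction of bounded norm. Put $L=\max(\ell(\gamma),1/h)$. Let $J$ be an interval of length at most $L$ on which $h/2\le h_t\le2h$. Let $\iota_t$ be the frequency of crossings of $\gamma$. Then $|\theta|\lesssim\iota_t$, and
\[\iota_t\le e^{ChL}\,h\,e^{-h\Phi_t/4},\qquad\Len_Y(J)^2\le e^{ChL}\,|J|\,\bigl(h\sup_J\iota_t\bigr)^{1/2}.\]
\end{proposition}

\begin{proof}
The bound on $\theta$ holds because $|\ell'(\eta)|\lesssim i(\eta,\gamma)$. Use a triangulation with $\gamma$ as a closed leaf and as the only marker curve. Let $i(w)$ be the number of crossings of $\gamma$ in the block $w$. We write $K$ for any constant of the form $e^{ChL}$.

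\emph{Crossing compared with winding.} Let $y^\pm$ be the base points on the two sides of $\tilde\gamma$, and let $\Psi^\infty=\lim(\Psi_\gamma(n)-n\ell(\gamma))$. Counting separating geodesics as in Lemma~\ref{gibbs} gives
\[D(y^-,\gamma^ny^+)=\Psi^\infty+G(a,\gamma^nb)+O(L)\]
for suitable $a,b$. Also $G(a,\gamma^nb)+G(a,\gamma^{n'}b)\ge|n-n'|\ell(\gamma)$. So $G(a,\gamma^nb)\ge\Phi/2+|n-n_0|\ell(\gamma)/4$, where $n_0$ is a minimizer. Since $\Psi_\gamma(n)\le\Psi^\infty+n\ell(\gamma)$, we obtain
\begin{equation}\label{eq:X}
X:=\sum_{n\in\mathbb Z}e^{-h_tD(y^-,\gamma^ny^+)}\le Ke^{-h_t\Phi_t/2}R_\gamma .
\end{equation}
As in Lemma~\ref{gibbs}, $\iota_t\approx m_0V_-V_+X\approx\sqrt{f_-f_+}\,X/R_\gamma$. This proves the bound on $\iota_t$.

\emph{Exponential tails.} Let $P_n=\sum_{i(w)=n}p(w)$. Cut a block at one of its crossings, and end both halves with markers at that lift of $\gamma$. The block is determined by the halves and the twisting at the crossing. So \eqref{eq:X} gives $P_{n+n'+1}\le KP_nP_{n'}$. Since $\sum P_n\le K$, some $n\le2K^2$ has $KP_n\le1/2$. Hence $P_n\le K_0e^{-n/K_0}$ for a constant $K_0$ of the same form as $K$.

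\emph{Comparing times.} By \eqref{eq:hat}, $|w|_t=|w|_{t'}+O(|t-t'|\,i(w)+L)$, and $\Psi_\gamma$ is independent of $t$. Divide $J$ into $K$ intervals so short that on each of them
\[p_t(w)\le Ke^{i(w)/(4K_0)}\,p_{t'}(w)\qquad\text{whenever }h_{t'}\le h_t .\]

\emph{Integration.} In Lemma~\ref{chain} the functions $\kappa$ are constant. By Lemma~\ref{schur}(1), changing the winding numbers multiplies all coefficients of the exponential sum $Z_j$ by a common constant, up to bounded factors. This changes the variance $(\log Z_j)''$ by a bounded factor. Therefore $m_t(\ell'')\lesssim\sum m_t(w)F_w(t)$, where $F_w\ge0$ and $\int_\R F_w\,dt\lesssim i(w)$.

Fix one of the short intervals, two types $i,j$, and an integer $l$. Consider the times at which $\sqrt{f_if_j}/h\in[2^{-l-1},2^{-l}]$, and let $t'$ minimize the entropy among them. At these times, $m_t(w)\le Ke^{i(w)/(4K_0)}m_{t'}(w)$ for blocks from $i$ to $j$. By Cauchy--Schwarz and the tail estimate, these times and blocks contribute to $\int m_t(\ell'')\,dt$ at most
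\[K\sum_wm_{t'}(w)\,i(w)\,e^{i(w)/(4K_0)}\le K\,\iota_{t'}^{1/2}\,(2^{-l}h)^{1/2}.\]
By Lemma~\ref{gibbs}(4), $l$ is bounded below. Sum over all choices and apply \eqref{eq:len}.
\end{proof}

\begin{corollary}\label{ray}
Let $\gamma$ be oriented outward, and $L=\max(\ell(\gamma),1/h)$.
\begin{enumerate}
\item If $\Phi\ge C_0L$, for a suitable constant $C_0$, the grafting ray has length $O(e^{-h\Phi/C})$.
\item Along a sequence with $h\ell(\gamma)$ bounded and $h\chi\to\infty$, the lengths of the grafting rays tend to zero.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Proposition~\ref{bend} to consecutive intervals of length $L$ and use \eqref{eq:out}. The bound on $\theta$ keeps the entropy within a factor two of $h$, and the lengths have the stated sum.

For (2), fix a large $u$. We have $\iota_t\le1/\chi_t=o(h)$ by \eqref{eq:out}. So on $[0,uL]$ the entropy is $(1+o(1))h$ and the length is $o(1)$. The rest of the ray has length $O(e^{-u/C})$ by (1).
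\end{proof}

\subsection{Limit points of multicurves}

Let $\cC$ be an oriented simple multicurve. Define $\Len_\cC$ by integrating the largest of the norms $\|\cdot\|_Y$ over the pieces $Y$ of $\cC$ that have maximal entropy. Write $\dist$ for the pressure distance on the completion of $\Hit(S)$.

\begin{proposition}\label{strata}
As the grafting times along all curves of $\cC$ tend to infinity, the graftings of $\rho$ converge to a point $\pi_\cC(\rho)$ of the completion. For a piecewise analytic path from $\rho$ to $\rho'$,
\[\dist(\pi_\cC(\rho),\pi_\cC(\rho'))\le\Len_\cC(\text{path}).\]
\end{proposition}

\begin{proof}
In this proof constants may depend on the path. The entropy of any grafting is at least the largest entropy $h_\cC$ of a piece. The height of a curve grows linearly with its grafting time, uniformly in the other times. So Corollary~\ref{ray}(1) gives the limit.

Let $\ell^u_t$ and $m^u_t$ refer to the grafting of an analytic path $\rho_t$ for time $u\ge1$ along all curves. We claim that $\ell^u_t(\eta)-\ell_t(\eta)$ and its first two $t$-derivatives are $O(u^2\,i(\eta,\cC))$. Write the holonomy in $\Lambda^k\R^d$ as a product of matrices of two kinds.
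\begin{itemize}
\item Transition matrices between consecutive lifts of $\cC$, in eigenbases placed at the feet of the common perpendicular. We divide each by a corner entry. The logarithms of the entries are then bounded in $C^2$, uniformly in the arc, by uniform contraction \cite{Ru79}.
\item Diagonal matrices $\Lambda^k\exp(n\lambda_t(\gamma)\pm uz)$. We divide each by the entry that is largest for $u=0$. The entries are then $O(e^{Cu-|n|/C})$, apart from one which is $e^{O(u)}$ and constant in $t$. Their logarithms have derivatives $O(|n|)$.
\end{itemize}
The removed factors do not depend on $u$. The variance computation of Lemma~\ref{chain} now gives the claim.

By Proposition~\ref{bend}, the $m^u_t$-frequency of crossings is $O(e^{-u/C})$. So $m^u_t$ has nearly the same integrals against $\ell^u_t$ and its two derivatives as against those of $\ell_t$. A limit of $m^u_t$ as $u\to\infty$ does not cross $\cC$. It has entropy at least $h_\cC$, by upper semicontinuity. Hence it is a convex combination of the measures of maximal entropy of the pieces with entropy $h_\cC$.

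By analyticity, the set of these pieces is locally constant outside finitely many times. At all other times $\theta^u\to-h_\cC'/h_\cC$, and $\limsup m^u((\ell^u)'')$ is at most the largest value of $m(\ell'')$ on these pieces. Both quantities are uniformly bounded. Integrate \eqref{eq:norm} over a short interval $J$ with non-exceptional endpoints and use Cauchy--Schwarz. The upper limit of the squared length is at most $|J|$ times the integral of the squared norm that defines $\Len_\cC$. If $J$ contains an exceptional time, it is $O(|J|)$. Refining the partition proves the inequality.
\end{proof}

In particular, $\pi_\cC(\rho)$ depends only on the restrictions of $\rho$ to the pieces. Moreover, $\dist(\pi_\cC(\rho),\pi_{\cC\cup\gamma}(\rho))$ is at most the $\Len_\cC$-length of the grafting ray of $\gamma$. We refer to the passage from $\cC$ to $\cC\cup\gamma$ as \emph{cutting} along $\gamma$.

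\section{Rescaling the coordinates}\label{s4}

We show here that a large piece can be shrunk along a short path, provided the coordinates are adapted to it. We work with sequences of representations, suppress the index, and pass to subsequences freely.

\subsection{Adapted triangulations}

Suppose that $Y$ is filled by a connected graph of length $B$. Deleting edges leaves a filling graph of one of finitely many topological types. So $Y$ has a \emph{model}: a hyperbolic metric and a triangulation, from a finite list up to homeomorphism, such that $\ell$ is $O(B)$ times the hyperbolic length. The geodesics meeting a fixed compact subset of the interior of $\tilde Y$ then have mass $O(B)$. Indeed, each of them crosses one of finitely many fixed closed geodesics within bounded hyperbolic distance.

\begin{lemma}\label{dich}
Let $\mathfrak S$ be the class of sequences that are $O(b)$, or the class of those that are $o(b)$, for a given positive sequence $b$. Suppose $\sys\in\mathfrak S$. After passing to a subsequence, one of the following holds.
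\begin{enumerate}
\item $Y$ is filled by a connected graph whose length is in $\mathfrak S$.
\item There is an interior simple curve $\gamma$ with $\ell(\gamma)\in\mathfrak S$ such that $\chi$ is not in $\mathfrak S$ along any subsequence.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider connected unions of non-peripheral closed geodesics whose length is in $\mathfrak S$ along a subsequence. Choose one that fills a subsurface of maximal complexity. If this is not $Y$, it has a boundary curve $\gamma$ interior to $Y$, and $\ell(\gamma)\in\mathfrak S$. If $\chi$ were in $\mathfrak S$, Lemma~\ref{height}(1) would give a curve that enlarges the subsurface.
\end{proof}

We call $Y$ \emph{thick} if it is filled by a connected graph of length $O(1/h)$. Then $\sys\asymp1/h$, by \eqref{eq:free}. We call $Y$ \emph{deep} if $h\sys\to\infty$. For a type $i$ on a boundary curve $c$, put $r_i=\frac12\min\{D(y_i,gy_i):g\in\Gamma_Y\setminus\langle c\rangle\}$.

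\begin{lemma}\label{adapted}
\begin{enumerate}
\item Suppose that $Y$ is filled by a connected graph of length $O(\sys)$. Use a model, with all closed leaves as marker curves. Then $N(\eta)\lesssim\ell(\eta)/\sys$ for non-peripheral $\eta$. If $Y$ is thick, the blocks with $N(w)\ge n$ have frequency $O(fe^{-n/C})$.
\item Let $Y$ have boundary and let $B\le\sys$. Take the boundary curves shorter than $B$ as marker curves. For a suitable triangulation, $N(\eta)\lesssim\ell(\eta)/B$ for non-peripheral $\eta$, and blocks from $i$ to $j$ satisfy
\[N(w)\lesssim1+\max(0,|w|-r_i-r_j)/B .\]
\item If all closed curves in $Y$ have length at least $B$, then $h\lesssim1/B$. In particular $S$ is never deep.
\end{enumerate}
\end{lemma}

Part (3) is a systolic inequality of the kind proved in \cite{MZ19}. The graph used below is a shortest system of loops, as in \cite{EW05}.

\begin{proof}
Call a segment \emph{minimal} if it realizes the distance in $Y$ between its endpoints. Fix an interior base point. Minimal segments issuing from it do not cross, since geodesics do not branch. The Dirichlet cells of its orbit form a locally finite cover of $\tilde Y$. So $\Gamma_Y$ is generated by non-crossing loops made of two minimal segments, and boundedly many of them suffice. Add a minimal segment to each boundary curve. We get a graph with boundedly many edges that cuts $Y$ into discs.

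Up to homeomorphism there are finitely many such graphs, and we fix a triangulation for each. Then $N(w)$ is at most a constant times one plus the number of crossings of $w$ with the graph. The same holds for closed curves without markers.

Suppose that a geodesic crosses two lifts $\tilde e$ and $g\tilde e$ of an edge, first at $p$ and then at $q$. Minimality gives $D(p,g^{-1}q)\le D(p,q)$. We use this in two ways.
\begin{itemize}
\item If $D(p,q)\le B/10$, then $g$ moves $p$ by at most $B/5$. All such elements are powers of a single conjugate of a marker curve. Otherwise they would produce a non-peripheral curve shorter than $B$.
\item If the geodesic starts at $y_i$ and $D(y_i,q)<r_i$, then $D(y_i,gy_i)<2r_i$. So $g$ is a power of the curve of type $i$.
\end{itemize}
Outside a fixed collar of $\tilde c$, any geodesic winds a bounded amount about $\tilde c$. A block stays outside a fixed collar of each marker curve. So it crosses boundedly many $\langle c\rangle$-translates of $\tilde e$. Therefore a block has boundedly many crossings within distance $r_i$ of its start, within distance $r_j$ of its end, and on each subsegment of length $B/10$. With the bound on the number of markers from the proof of Lemma~\ref{gibbs}(4), this proves (2). Counting crossing sequences proves (3).

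For the first claim of (1), apply the first of the two arguments to filling curves of the model, cut into boundedly many segments of length at most $\sys/10$.

Now let $Y$ be thick, and condition on the past of a geodesic at a moment when it passes from one run to the next. It is then in a fixed compact part of the interior of the model, so the Gromov product at a nearby point $p$ is $O(1/h)$. The forward endpoints that produce a marker within boundedly many leaves contain an interval from a finite list. Finitely many translates of such an interval cover the limit set, and the translating elements move $p$ by $O(1/h)$. So the interval has conditional probability $\gtrsim1$. This gives the exponential tail.
\end{proof}

\subsection{The rescaling paths}

In the first part of the next statement, a thick piece has the triangulation of Lemma~\ref{adapted}(1). In all other cases we use that of Lemma~\ref{adapted}(2), with $B=\sys$. The symbols $h$ and $\sys$ refer to the starting point $x$.

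\begin{proposition}\label{scale}
\begin{enumerate}
\item Let $Y$ be thick or deep, with $h\to0$. If $Y=S$, assume that the gaps of the closed leaf are $\gtrsim1/h$. Let $h_1$ be small. As $s$ decreases from $1$, the entropy of $sx$ is $\asymp h/s$ until it reaches $h_1$. This path has length $O(\sqrt{h_1})$.
\item Let $Y$ have boundary, with $\sys\to\infty$, and fix $K\ge1$ and $h_*>0$. Write $x=x_0+x_1$, where $x_0$ is bounded and has boundary gaps $\min(\alpha,K)$ in place of the gaps $\alpha$ of $x$. Let $\Sigma_0$ be large, and follow $x_0+sx_1$ as $s$ decreases from $1$ to $\Sigma_0/\sys$. The endpoint has bounded systole. The part of the path with entropy at least $h_*$ has length $O(\Sigma_0^{-1/4})$. If $h\ge2h_*$, the entropy stays above $h_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1) put $x_0=0$ and $x_1=x$. Let $T=T_{x_1}$ and $\Sigma=s\sys$. As long as $\Sigma$ is large, Lemma~\ref{adapted} and the tropical approximation give
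\begin{equation}\label{eq:trop}
\ell_s(\bar\eta)=sT(\bar\eta)+O(N(\eta)),\qquad sT(\bar\eta)\gtrsim\Sigma\,N(\eta).
\end{equation}
So $f\le\bar N\lesssim1/\Sigma$, and the systole at time $s$ is $\asymp\Sigma$. In case (2), if there is no marker curve, the entropy is $O(1/\Sigma)$ and there is nothing more to prove.

A dot denotes $s\,\partial_s$. Put $\vartheta=m(\dot\ell)$, so that $\dot h_s=-h_s\vartheta$, and put $\delta=\vartheta-1+2h_s$. In the parameter $\log s$, formula \eqref{eq:norm} becomes
\begin{equation}\label{eq:speed}
\|\dot\rho\|^2=-\dot\delta-\vartheta\delta+s^2m(\ell'').
\end{equation}

\emph{The first derivative.} By convexity, $\vartheta$ lies between $2m(\ell_s-\ell_{s/2})$ and $m(\ell_{2s}-\ell_s)$. We evaluate these with \eqref{eq:trunc} and \eqref{eq:trop}.

In case (1), $\Psi_c(n)$ is linear in $s$ up to $O(1+\log n)$. So Lemma~\ref{entropy} gives $|\vartheta-1|\lesssim\bar N+W\lesssim1/\Sigma+h_s$. Since $\sys\gtrsim1/h$, integration shows that $h_s\asymp h/s$ while $h_s\le h_1$. Thus $\Sigma\gtrsim1/h_s$ and $|\delta|\lesssim h_s$. The piece stays thick or deep.

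In case (2), a marker curve either has constant eigenvalues or has $\ell_{x_0}(c)\gtrsim1$. In both situations \eqref{eq:Psi} gives
\[\Psi_c(n)=s\,n\,\ell_{x_1}(c)+2\log n+O(1+n\ell_{x_0}(c)).\]
Suppose $h_s\gtrsim1$. By Lemma~\ref{entropy}, the error has bounded mean per marker. So $\vartheta=1-2W+O(1/\Sigma)$ and $\vartheta\ge-C/\Sigma$. The second inequality proves the last assertion of (2). Lemma~\ref{entropy} with $\beta=1/\Sigma$ gives $W=h_s+O(\Sigma^{-1}\log\Sigma)$. Hence $|\delta|\lesssim\Sigma^{-1/2}$. In particular $\vartheta$ is bounded, so $h_s\gtrsim1$ on every dyadic interval on which $h_s$ reaches $h_*$.

\emph{The second derivative.} Consider a minor $Z_j$ from Lemma~\ref{chain}, belonging to a block $w$. The tropical approximation and \eqref{eq:doubling} give
\[Z_j(3s/2)\,Z_j(s/2)\le e^{C(N(w)+1)}Z_j(s)^2 .\]
If $X,X'$ are independent copies of its random exponent, this says $\mathbb E\cosh(s(X-X')/2)\le e^{C(N(w)+1)}$. Hence $s^2(\log Z_j)''\lesssim(N(w)+1)^2$. Each minor $Z$ occurring in a function $\kappa$ satisfies $s(\log Z)'=\log Z+O(1)$ and $s^2(\log Z)''=O(1)$. Since $\kappa\asymp1$, both $s(\log\kappa)'$ and $s^2(\log\kappa)''$ are bounded. Therefore
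\[s^2m(\ell'')\lesssim\sum_wm(w)(N(w)+1)^2 .\]

We claim that this sum is $O(1/\Sigma)$. For thick pieces this is Lemma~\ref{adapted}(1). In the other cases, $h_s\Sigma$ is as large as we like, and the marker curves have length $O(\Sigma)$. A loop realizing $2r_i$ at $s=1$ consists of two minimal segments, so it is simple. It defines a block $w_i$ with $|w_i|_1\le2r_i+O(\sys)$ and $N(w_i)\lesssim1$. By \eqref{eq:free}, $R_c\lesssim\exp(h_s(|w_i|_s+C\Sigma))$. By \eqref{eq:hat} and \eqref{eq:trop}, every block satisfies $|w|_s=s|w|_1+O(N(w)+\Sigma)$. So Lemma~\ref{adapted}(2) gives
\[|w|_s-\tfrac12|w_i|_s-\tfrac12|w_j|_s\ge\Sigma\,(N(w)/C-C).\]
By Lemma~\ref{gibbs}(2), $m(w)\lesssim f\min\bigl(1,e^{-h_s\Sigma(N(w)/C-C)}\bigr)$. There are at most $C^{n+1}$ blocks with $N(w)=n$, so the claim follows.

Now integrate \eqref{eq:speed} over a dyadic interval. The squared length is $O(h_s)$ in case (1) and $O(\Sigma^{-1/2})$ in case (2). Summing the geometric series completes the proof.
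\end{proof}

\subsection{Opening cusps}

A bounded set of coordinates need not be relatively compact in $\Hit(Y)$, because boundary gaps can tend to zero. Let $x_F$ be the coordinates of a Fuchsian representation with boundary lengths one.

\begin{lemma}\label{cusp}
Let $Y$ have boundary, and let $x$ range over a bounded subset of the closure of $\Hit(Y)$. There is $\beta>0$ such that the path $x+tx_F$, $0<t\le t_0\le1$, has length $O(t_0^{\beta/2})$.
\end{lemma}

\begin{proof}
The piece is thick, with $h\asymp1$. Take all boundary curves as marker curves. By \eqref{eq:free}, $R_c\asymp1$. By \eqref{eq:Psi}, there is $\beta\in(0,\frac12)$ such that for each $c$ either $\ell(c)\ge\beta$ or $h\ge\frac12+\beta$. Also $\ell(c)\ge t$. In the first case the winding number has bounded moments. In the second its law is $O(\min(n^{-1-2\beta},e^{-nt/2}))$. In both cases the mean of $n^j$ is $O(t^{\beta-j})$ for $j=1,2$.

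The exponents in a minor are bounded by a constant times the number of triangles crossed. So Lemmas~\ref{chain} and~\ref{adapted}(1) give $|\theta|\lesssim t^{\beta-1}$ and $m(\ell'')\lesssim t^{\beta-2}$. Apply \eqref{eq:len} on dyadic intervals.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{s5}

Suppose that the moduli space contains an infinite sequence of points at mutual distance at least $\varepsilon>0$. We modify representatives $\rho$ of this sequence together with a multicurve $\cC$, which is empty at first. We perform a bounded number of operations. Each moves $\pi_\cC(\rho)$, for all late terms of a subsequence, by an amount that we may prescribe as small as we like. At the end the points will lie in a compact set modulo $\Mod(S)$, which is a contradiction.

Applying mapping classes, we may assume at each stage that $\cC$ and the triangulations do not depend on the index. Call a piece \emph{bounded} if it is thick and its entropy is bounded below.

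\emph{Step 1: cutting.} Suppose that a piece is neither thick nor deep along any subsequence. Lemma~\ref{dich}, for the class $O(1/h)$, gives an interior curve with $h\ell(\gamma)$ bounded and $h\chi\to\infty$. Orient it outward and cut along it. By Corollary~\ref{ray}(2) the cost tends to zero. We repeat this until every piece is thick or deep, and until each entropy converges. The pieces that are not bounded then have $\sys\to\infty$. If all pieces are bounded, we go to Step 4.

\emph{Step 2: all entropies tend to zero.} If $\cC$ is empty, then $S$ is thick, and we first arrange the hypothesis on the gaps in Proposition~\ref{scale}(1). Let $\gamma$ be the closed leaf of the model, and let $\gamma'$ be a curve of the model that crosses it once. After bending along $\gamma'$ by $x$, the holonomy of $\gamma$ is $Me^x$ with $M$ totally positive. Its eigenvalues are positive, so
\[\omega_k(\lambda(Me^x))=\max_{|I|=k}\,(\log M_{II}+x_I)+O(1),\]
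where $M_{II}$ are the principal minors. Thus each gap $2\omega_k-\omega_{k-1}-\omega_{k+1}$ is within $O(1)$ of a piecewise affine function with boundedly many pieces. None of these pieces has slope zero, since $2\cdot1_I\ne1_{I'}+1_{I''}$ when $|I'|\ne|I''|$. Hence, for any fixed small $u>0$, some $x$ with $|x|\le u/h$ makes all gaps $\gtrsim u/h$. By Proposition~\ref{bend} this bending costs $O(\sqrt u)$, and $S$ stays thick.

Now multiply the coordinates of all pieces by a common factor $s$. The eigenvalues continue to match along $\cC$. Stop when the largest entropy equals a small constant $h_1$. By Propositions~\ref{strata} and~\ref{scale}(1), the cost is $O(\sqrt{h_1})$. Return to Step 1.

\emph{Step 3: the largest entropy is at least $2h_*>0$.} Choose $K\ge1$ larger than the boundary gaps of all bounded pieces. Leave these pieces unchanged, and apply Proposition~\ref{scale}(2) to all other pieces with a common parameter $s$. The eigenvalues again match along $\cC$. Stop when the first of these pieces reaches the end of its path. The largest entropy stays above $h_*$, so the cost is $O(\Sigma_0^{-1/4})$. Return to Step 1.

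After Step 3, a piece that was not bounded has bounded systole. In Step 1 it is either cut or found to be bounded. After Step 2, either a cut occurs or the next step is not Step 2. Bounded pieces are never changed. Hence the procedure stops after a number of steps bounded in terms of $g$.

\emph{Step 4: all pieces are bounded.} If $\cC$ is empty, Lemma~\ref{proper} shows that the representations lie in a compact subset of $\Hit(S)$, up to the action of $\Mod(S)$. Otherwise it shows that the coordinates of all pieces in their models are bounded. Add $t_0x_F$ to each of them. By Lemma~\ref{cusp}, the cost is $O(t_0^{\beta/2})$. The coordinates now lie in compact subsets of the cones $\Hit(Y)$. By Proposition~\ref{strata}, $\pi_\cC$ is continuous in these coordinates. This gives the required compact set. \qed

\section{A fixed point in the completion}\label{s6}

Let $\gamma$ be an oriented non-separating simple closed curve, and let $Y$ be its complement. We attach to $\gamma$ a point $*_\gamma$ of the completion, by pinching $\gamma$ and making all other curves of $Y$ long. We then show that this point does not depend on $\gamma$.

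Triangulate $Y$ as follows. Collapse the two boundary curves to points. Present the resulting surface of genus $g-1$ as a $(4g-4)$-gon with its vertices at one point, and cone from the other point. There are $4g-4$ triangles, each with two corners at the first point and one at the second. Both boundary curves are marker curves. Let $V$ be the vector space of coordinates whose boundary gaps vanish, and put
\[V^+=\Bigl\{x\in V:\ \inf_\eta T_x(\bar\eta)/N(\eta)>0\Bigr\},\]
where $\eta$ is non-peripheral. This is an open cone.

\subsection{Connectedness of $V^+$}

For a positively oriented ideal triangle $\Delta=(a,b,c)$, put
\[\tau(\Delta)=\log\frac{\langle a,b\rangle_1\langle b,c\rangle_1\langle c,a\rangle_1}{\langle b,a\rangle_1\langle c,b\rangle_1\langle a,c\rangle_1}.\]
Up to sign, this is the sum of the logarithms of all triple ratios of $\Delta$, since their product telescopes.

\begin{lemma}\label{triple}
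If $Y$ is filled by a connected graph of length $B$, then $|\tau(\Delta)-\tau(\Delta')|\lesssim B$ for any two triangles of any triangulation of $Y$.
\end{lemma}

\begin{proof}
Say that a triangle lies on the left of a geodesic if two of its vertices do. Move one vertex at a time and use \eqref{eq:box}. This shows that $\tau(\Delta')-\tau(\Delta)$ is the signed $\mu_1$-mass of the oriented geodesics separating $\Delta$ from $\Delta'$. The same signed mass for two points $p,p'$ is additive and is $O(D(p,p'))$. It vanishes when $p'\in\Gamma_Yp$, since a closed geodesic is crossed by the same mass from both sides.

Use the model metric, and let $p,p'$ be the centers of the triangles. An embedded ideal triangle has no closed side. By compactness, the inscribed discs therefore project into a fixed compact subset of the interior of $Y$. So the signed mass for $p,p'$ is $O(B)$. A geodesic separating a center from two vertices of its triangle meets the inscribed disc. So replacing the triangles by their centers causes an error $O(B)$.
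\end{proof}

\begin{proposition}\label{conn}
The set $V\setminus V^+$ lies in a countable union of subspaces of codimension at least two. Hence $V^+$ is non-empty and connected.
\end{proposition}

\begin{proof}
Let $x\in V\setminus V^+$, and consider $Ax+x_F$ as $A\to\infty$. Fixed curves have length $O(A)$. By Lemma~\ref{adapted}(1), we must have $\sys=o(A)$. Apply Lemma~\ref{dich} to the class $o(A)$.

In its first case, Lemma~\ref{triple} shows that $\tau$ takes the same value on all triangles at $x$. Consider the vectors whose edge coordinates vanish and whose triple ratio coordinates all equal $t_\Delta$ on each triangle $\Delta$, with $\sum t_\Delta=0$. They lie in $V$, because all triangles have the same corners. They show that our condition has codimension at least three.

In the second case, $\chi\gtrsim A$. So the short curve has bounded intersection with every fixed curve, and it is constant along a subsequence. Thus $T_x(\eta)=0$ for some non-peripheral simple curve $\eta$. The holonomy of $\eta$ is a product of nonnegative triangular matrices of determinant one. The product of their diagonal parts therefore has all exponents zero. So the linear forms $\zeta_1,\dots,\zeta_{d-1}$ that give the differences of consecutive exponents vanish at $x$. We show that they have rank at least two on $V$.

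First give each edge $e$ a shear $s_e$, the same in all $d-1$ coordinates, with sum zero at both boundary curves. Then $\zeta_1=\zeta_{d-1}=\sum i(\eta,e)s_e$. This can be made non-zero. Otherwise $\eta$ would have equally many arcs in all corners at each boundary curve, and would be peripheral.

It remains to find a vector of $V$ with $\zeta_1\ne\zeta_{d-1}$. If $\eta$ is non-separating, it has non-zero algebraic intersection with a side of the polygon. Shear along this side by $z$. The contributions of its two ends to the boundary gaps cancel, while $\zeta_1=-\zeta_{d-1}\ne0$.

If $\eta$ bounds a subsurface $U$, use the vectors $(t_\Delta)$. A left turn in $\Delta$ contributes $(d-2)t_\Delta$ to $\zeta_1-\zeta_{d-1}$, and a right turn contributes the opposite, up to a global sign. At a corner with vertex $v$, the number of left turns minus the number of right turns is $1_U(v)-1_U(o_\Delta)$. Here $o_\Delta$ is the central region of $\Delta\setminus\eta$. Hence
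\[\zeta_1-\zeta_{d-1}=\pm3(d-2)\sum_{o_\Delta\subset U}t_\Delta .\]
Both $U$ and its complement have negative Euler characteristic, so both contain central regions. This sum can therefore be made non-zero.
\end{proof}

\subsection{The point attached to a curve}

For $x\in V$, the limit $p(x)=\lim_{\varepsilon\to0}\pi_\gamma(x+\varepsilon x_F)$ exists by Lemma~\ref{cusp}. The convergence is uniform on bounded sets.

\begin{lemma}\label{extreme}
If $x,x'$ lie in a fixed compact convex subset of $V^+$, then $\dist(p(Ax),p(Ax'))\lesssim e^{-A/C}$ for large $A$.
\end{lemma}

\begin{proof}
Consider the segment from $Ax+\varepsilon x_F$ to $Ax'+\varepsilon x_F$, parametrized by $[0,1]$. By \eqref{eq:free}, $R_c\lesssim e^{CA}$. So \eqref{eq:Psi} forces $h\ge\frac12-o(1)$ as $\varepsilon\to0$. By \eqref{eq:trunc} and \eqref{eq:Psi}, we have $1=m(\ell)\ge2W+A\bar N/C_1$ for some constant $C_1$. Apply Lemma~\ref{entropy} with $\beta=e^{-A/C_2}$, where $C_2$ is large. This gives
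\[h\le\tfrac12+\beta-A\bar N/(4C_1).\]
Hence $f\le\bar N\lesssim e^{-A/C_2}$ when $\varepsilon$ is small enough.

By \eqref{eq:hat}, $|w|\ge AN(w)/C-C$. So Lemma~\ref{gibbs}(2) gives $\sum m(w)(N(w)+1)^2\lesssim f$. The boundary eigenvalues are constant along the segment, and a minor of a product of triangular matrices involves boundedly many off-diagonal entries. So the exponents in $Z_j$ are $O(A(N(w)+1))$, whatever the winding numbers. By Lemma~\ref{chain}, $|\theta|+m(\ell'')\lesssim A^2e^{-A/C_2}$. Conclude with \eqref{eq:len}.
\end{proof}

Applied to $x$ and $2x$, the lemma shows that $p(Ax)$ converges as $A\to\infty$. By Proposition~\ref{conn}, the limit $*_\gamma$ does not depend on $x\in V^+$, and the convergence is uniform on compact subsets of $V^+$.

This limit has a description without coordinates. Let $\rho_{A,\varepsilon}$ be representations in which $\gamma$ has the eigenvalues of a Fuchsian curve of length $\varepsilon$. Suppose that in $Y$ each fixed curve has length $O(A)$ and $\sys\gtrsim A$. Then
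\begin{equation}\label{eq:star}
\lim_{A\to\infty}\limsup_{\varepsilon\to0}\dist\bigl(\pi_\gamma(\rho_{A,\varepsilon}),*_\gamma\bigr)=0 .
\end{equation}
Indeed, by Lemmas~\ref{proper} and~\ref{adapted}(1), the coordinates are $Ax+\varepsilon x_F$ with $x$ in a compact subset of $V^+$. The hypotheses of \eqref{eq:star} are preserved by mapping classes. So $*_\gamma$ does not depend on the triangulation, and $\psi(*_\gamma)=*_{\psi\gamma}$ for all $\psi\in\Mod(S)$.

\subsection{Proof of Theorem~\ref{B}}

Join two non-separating curves by an edge if they are disjoint and their union has connected complement. For $g\ge2$ this graph is connected \cite{Ha85}. It therefore suffices to prove $*_\gamma=*_{\gamma'}$ for adjacent curves with arbitrary orientations.

Choose an oriented pants decomposition $\cC$ containing $\gamma$, $\gamma'$ and the boundaries $\partial,\partial'$ of disjoint one-holed tori around them. If $g=2$, then $\partial=\partial'$. Let $P$ and $P'$ be the pairs of pants in these two tori.

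Fix a non-zero vector $v$ of coordinates for a pair of pants, with zero boundary gaps. Every non-peripheral curve fills a pair of pants. So Lemma~\ref{proper} shows that $x_F+tv$ has systole $\gtrsim t$, and Lemma~\ref{adapted}(1) gives $T_v(\bar\eta)\gtrsim N(\eta)$. Let $x_b$ be the coordinates of a Fuchsian pair of pants with boundary lengths at most $A$, where $A\ge1$. Applying \eqref{eq:trunc} twice, we get for non-peripheral $\eta$
\begin{equation}\label{eq:pants}
\ell_{x_b+tv}(\eta)\ge\ell_{x_b}(\eta)+(t/C-CA)\,N(\eta).
\end{equation}
Fix $M$ so large that the last term is at least $AN(\eta)$ for $t\ge MA$. By convexity, all lengths are nondecreasing in $t$ for $t\ge MA$.

Define $\rho_{A,\varepsilon}$ as follows. Give $\gamma$ the Fuchsian length $\varepsilon$, and give all other curves of $\cC$ the Fuchsian length $A$. Give each pair of pants the coordinates $x_b+MAv$. Glue along the other curves with parameter $M'Az$. For large $M'$, Lemma~\ref{height} shows that these curves are outward, with heights at least any prescribed multiple of $A$. The family satisfies the hypotheses of \eqref{eq:star}.

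Let $A$ be large and $\varepsilon$ small. The entropy of $P$ exceeds $1/4$, as in the proof of Lemma~\ref{extreme}. By Corollary~\ref{ray}(1), cutting along $\partial$ costs $O(e^{-A/C})$. In the other piece all closed curves have length $\gtrsim A$. By \eqref{eq:out}, this remains true while we cut along the remaining curves of $\cC$. So the entropy there stays $O(1/A)$ by Lemma~\ref{adapted}(3), and these cuts cost nothing.

Next we deform $P'$ in three stages.
\begin{enumerate}
\item Increase $t$ from $MA$ to a very large value.
\item Decrease the length of $\gamma'$ from $A$ to $\varepsilon$.
\item Decrease $t$ back to $MA$.
\end{enumerate}
In the first two stages, \eqref{eq:pants} keeps the entropy of $P'$ below $1/4$, if the large value is chosen in terms of $\varepsilon$. In the third stage the entropy of $P'$ is monotone and analytic. It reaches that of $P$ only at the end, when $P'$ is a copy of $P$. So $P$ is the only piece of maximal entropy until that moment, and it does not move. The path has $\Len_\cC$-length zero.

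We have arrived at the point $q_{A,\varepsilon}$ given by $\pi_\cC$ when both $\gamma$ and $\gamma'$ have length $\varepsilon$. By \eqref{eq:star}, it tends to $*_\gamma$ as first $\varepsilon\to0$ and then $A\to\infty$. Its description is symmetric in $\gamma$ and $\gamma'$, so it also tends to $*_{\gamma'}$. \qed

\end{document}
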